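\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Div}{div}

\begin{document}
\title{Isoperimetric inequality, finite total scalar curvature and Yamabe constant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove an isoperimetric inequality of Fiala--Huber type on three-manifolds, assuming neither conformal flatness nor any bound on the Ricci curvature. The constant depends only on the Yamabe constant, the total scalar curvature and a Betti number. The main step is a lower bound for integrals of the Green function over an arbitrary surface enclosing the pole. For nonnegative scalar curvature we find the sharp bound, which gives a sharp conformally invariant Poincar\'e inequality and a uniform isoperimetric inequality for Yamabe metrics. The passage from the $L^2$ Sobolev inequality to the isoperimetric inequality that underlies these results fails in every dimension $n\geq4$.
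\end{abstract}

\section{Introduction}

Fiala \cite{Fi} and Huber \cite{Hu} found that on a complete simply connected open surface, one integral of the Gaussian curvature controls the isoperimetric ratio of every domain:
\begin{equation}\label{FH}
|\partial\Omega|^2\geq 2\Big(2\pi-\int_M K^+dv\Big)|\Omega|.
\end{equation}
Li and Tam \cite{LT} later obtained an isoperimetric inequality, with a constant depending on the surface, when $K$ is integrable and $\int K\,dv<2\pi$.

In higher dimensions the problem has been studied mostly through $Q$-curvature. For normal metrics $e^{2w}|dx|^2$ on $\mathbb R^4$, Chang, Qing and Yang \cite{CQY} expressed the isoperimetric ratio at infinity by the total $Q$-curvature. Bonk, Heinonen and Saksman \cite{BHS} treated all domains when $\int|Q|dv$ is small. Wang removed the smallness in \cite{W1}, and showed in \cite{W2} that the constant depends only on $\int Q^+dv$ and $\int Q^-dv$ when the former is below the critical value. Li and Xu \cite{LX} recently found the sharp constant for $Q\geq0$. Aldana, Carron and Tapie \cite{ACT} obtained related results from the $L^{n/2}$ norm of the scalar curvature. All these works take place in a conformal class fixed in advance, usually the flat one. This costs nothing in (\ref{FH}), but from dimension three on it excludes almost every metric.

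In this paper we prove an inequality like (\ref{FH}) for arbitrary metrics in dimension three. The conformal class enters through one number, its Yamabe constant
$$Y=\inf_{0\neq f\in C_c^\infty(M)}\frac{\int_M(8|\nabla f|^2+Rf^2)\,dv}{\|f\|_6^2},$$
where $R$ is the scalar curvature. Our manifolds are connected. A domain is a relatively compact open set with smooth boundary, possibly disconnected. We write
$$\beta=\int_M(R^-)^{3/2}dv,\qquad
b=\begin{cases}\dim H_2(M;\mathbb Z_2)&\text{if $M$ is noncompact,}\\ b_1(M)&\text{if $M$ is closed.}\end{cases}$$
Thus $b=0$ for $\mathbb R^3$ and $S^3$. Unless stated otherwise, $c$ and $C$ are positive absolute constants.

\begin{theorem}\label{T1}
Let $(M^3,g)$ be complete and noncompact, with $b<\infty$ and $\beta<\infty$. If
$$\alpha:=\|R^+\|_{3/2}<Y,$$
then every domain $\Omega\subset M$ satisfies
\begin{equation}\label{iso}
|\partial\Omega|\geq c\,\frac{(Y-\alpha)^2}{1+b+\beta}\,|\Omega|^{2/3}.
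\end{equation}
\end{theorem}

The hypothesis $\alpha<Y$ serves only to provide an $L^2$ Sobolev inequality. Theorem \ref{T1} is a special case of the next result, which also covers closed manifolds and puts no condition on $R^+$.

\begin{theorem}\label{main}
Let $(M^3,g)$ be complete, with $b<\infty$ and $\beta<\infty$, and let $S>0$.

{\rm(i)} If $M$ is noncompact and $S\|f\|_6^2\leq\|\nabla f\|_2^2$ for all $f\in C_c^\infty(M)$, then every domain satisfies
$$|\partial\Omega|\geq\frac{c\,S^2}{1+b+\beta}\,|\Omega|^{2/3}.$$

{\rm(ii)} If $M$ is closed and $S\|f-\bar f\|_6^2\leq\|\nabla f\|_2^2$ for all $f\in C^\infty(M)$, where $\bar f$ is the average of $f$, then every domain satisfies
$$|\partial\Omega|\geq\frac{c\,S^2}{1+b+\beta}\,\min\{|\Omega|,|M\setminus\Omega|\}^{2/3}.$$
\end{theorem}

\begin{remark}
The isoperimetric inequality implies the $L^p$ Sobolev inequality for all $1\leq p<3$. So on these manifolds the $L^2$ Sobolev inequality and the isoperimetric inequality are equivalent.
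\end{remark}

\begin{remark}
We do not determine the best value of $c$. However, the threshold $Y$ and the exponent $2$ in (\ref{iso}) are optimal, and so is the order $1/b$ in Theorem \ref{main}(ii). See Section 5.
\end{remark}

In general the $L^2$ Sobolev inequality does not imply the isoperimetric inequality \cite{CoL}. The classical converse, due to Varopoulos \cite{Va}, needs nonnegative Ricci curvature. For scalar curvature, the closest earlier result that we know is by Mazurowski and Yao \cite{MY}. They control the isoperimetric constant of scalar-flat, asymptotically flat metrics on $\mathbb R^3$ whose Sobolev constant is nearly Euclidean. Theorem \ref{main} needs no asymptotics, no sign condition and no closeness to a model.

When the scalar curvature can be made nonnegative, our key estimate has a sharp form. We normalize the Green function $G_y=G(y,\cdot)$ of $-\Delta+V$ by $(-\Delta+V)G_y=4\pi\delta_y$, so that $G_y(x)=1/|x-y|$ for the Euclidean Laplacian.

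\begin{theorem}\label{sharp}
{\rm(i)} Let $(M^3,g)$ be complete and noncompact, with $R\geq0$ and $b<\infty$. Let $G_y$ be a positive Green function of the Laplacian. Then for every domain $\Omega\ni y$ and every $f\in C_c^\infty(M)$,
$$\int_{\partial\Omega}G_y^2\,dA\geq\frac{4\pi}{1+b},\qquad
|f(y)|\leq\frac{1+b}{4\pi}\int_MG_y^2\,|\nabla f|\,dv.$$

{\rm(ii)} Let $(M^3,g)$ be closed with $Y>0$, and let $G$ be the Green function of $-\Delta+R/8$. Let $y\neq z$. Then for every domain with $y\in\Omega$ and $z\notin\overline\Omega$, and every $f\in C^\infty(M)$,
$$\int_{\partial\Omega}\frac{G_y^2G_z^2}{G(y,z)^2}\,dA\geq\frac{4\pi}{1+b},\qquad
|f(y)-f(z)|\leq\frac{1+b}{4\pi}\int_M\frac{G_y^2G_z^2}{G(y,z)^2}\,|\nabla f|\,dv.$$
\end{theorem}

The inequalities in (ii) are conformally invariant, and they are sharp on the round sphere. So every positive conformal class on $S^3$ satisfies the sharp pointwise Poincar\'e inequality of the round one. In this respect it behaves like the strong $A_\infty$ deformations of David and Semmes \cite{DS}, on which \cite{W1,W2} rely. As an application we get an inequality in the spirit of L\'evy and Gromov for Yamabe metrics, the metrics for which constant functions attain $Y$. Every conformal class on a closed manifold contains one \cite{LP}.

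\begin{corollary}\label{yam}
Let $g$ be a Yamabe metric of volume one on a closed three-manifold, with $Y>0$. Then every domain satisfies
$$|\partial\Omega|\geq\frac{Y^2}{3600\pi(1+b_1(M))}\big(|\Omega|\,|M\setminus\Omega|\big)^{2/3}.$$
\end{corollary}

In higher dimensions scalar curvature is too weak for Theorem \ref{main}, even if it is bounded and the manifold is fixed.

\begin{theorem}\label{high}
For each $n\geq4$ there is a sequence of metrics of volume one on $S^1\times(T^{n-1}\#T^{n-1})$ with the following properties. The scalar curvatures are uniformly bounded. The inequality $S\|f-\bar f\|_{2n/(n-2)}^2\leq\|\nabla f\|_2^2$ holds with a uniform $S>0$. There are domains $\Omega_j$ with $|\Omega_j|=1/2$ and $|\partial\Omega_j|\to0$.
\end{theorem}

Section 2 collects facts about Green functions. Section 3 proves Theorems \ref{main} and \ref{T1}. We use no pointwise gradient estimate. Instead we truncate $\nabla G$ to a vector field of controlled length, and use the Gauss--Bonnet theorem on level sets to show that little flux is lost. Section 4 proves Theorem \ref{sharp} and Corollary \ref{yam} by a different method, based on stable surfaces. Section 5 contains the examples.

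\section{Green function}

Call a compact connected region with smooth boundary in a noncompact manifold \emph{filled} if no component of its complement is relatively compact. Any compact connected smooth region can be filled by adding the relatively compact components of its complement. This only deletes boundary components. Let $k(M)$ be the supremum of the number of boundary components of filled regions in $M$.

\begin{lemma}\label{top}
If $M^3$ is noncompact, then $k(M)\leq1+b$. If $M^3$ is closed and $z\in M$, then $k(M\setminus\{z\})\leq1+b$.
\end{lemma}

\begin{proof}
Let $U$ be filled, with $m$ boundary components. In the first case, a nonempty family of these components that is null-homologous mod $2$ bounds a compact region. That region can only be $U$. Hence any $m-1$ of the components are independent in $H_2(M;\mathbb Z_2)$. In the second case $U$ and $M\setminus U$ are both connected. So $M$ maps onto the graph with two vertices joined by $m$ edges, surjectively on $\pi_1$, and $b_1(M)\geq m-1$.
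\end{proof}

\begin{lemma}\label{green}
Suppose either that $M^3$ is complete and noncompact and $V=0$, or that $M^3$ is closed and $V$ is a positive constant. Suppose that $\sigma\|f\|_6^2\leq\int(|\nabla f|^2+Vf^2)dv$ on $C_c^\infty(M)$, with $\sigma>0$. Then $-\Delta+V$ has a positive symmetric Green function, and for $0<s<3$ and every measurable set $E$,
\begin{equation}\label{Gs}
\int_EG_y^s\,dv\leq\frac3{3-s}\Big(\frac{4\pi}\sigma\Big)^s|E|^{1-s/3}.
\end{equation}
In the noncompact case $G_y$ tends to zero at infinity.
\end{lemma}

\begin{proof}
Testing the equation with $\min\{G_y,t\}$ gives
\begin{equation}\label{trunc}
\sigma\|\min\{G_y,t\}\|_6^2\leq4\pi t.
\end{equation}
In the noncompact case we do this first for the Dirichlet Green functions of an exhaustion. By (\ref{trunc}) their increasing limit is finite, and it satisfies (\ref{trunc}) too. Hence $|\{G_y>t\}|\leq(4\pi/\sigma t)^3$. The decreasing rearrangement of $G_y$ is therefore at most $(4\pi/\sigma)v^{-1/3}$, which gives (\ref{Gs}).

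In the noncompact case the maximum principle on the exhaustion bounds $G_y$ outside $B(y,1)$, so it is in $L^6$ there. Moser iteration, which needs only the Sobolev inequality, gives $G_y(x)\leq C(\sigma)\|G_y\|_{L^6(B(x,1))}$ for $d(x,y)>2$. This tends to zero at infinity.
\end{proof}

Closed manifolds are reduced to noncompact ones by the usual conformal blow-up.

\begin{lemma}\label{blow}
Let $M^3$ be closed and $V\in C^\infty(M)$. Suppose $-\Delta+V$ is positive, with Green function $G$, and let $y\neq z$. Then $\hat g=G_z^4g$ is complete on $M\setminus\{z\}$, with scalar curvature $(R-8V)G_z^{-4}$. The function $\hat G=G_y/(G(y,z)G_z)$ is a Green function of its Laplacian with pole $y$, and tends to zero at $z$. Moreover
\begin{equation}\label{hat}
\hat G^s\,d\hat A=G(y,z)^{-s}\,G_y^s\,G_z^{4-s}\,dA.
\end{equation}
\end{lemma}

\begin{proof}
Completeness and decay follow from $G_z\sim1/d(z,\cdot)$. The scalar curvature is $G_z^{-5}(-8\Delta+R)G_z$. On $M\setminus\{z\}$ we have
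$$\Div\big(G_z^2\nabla(G_y/G_z)\big)=G_z\Delta G_y-G_y\Delta G_z=-4\pi G(y,z)\delta_y.$$
Since $\hat\Delta f\,d\hat v=\Div(G_z^2\nabla f)\,dv$ and $d\hat A=G_z^4dA$, the lemma follows.
\end{proof}

\begin{lemma}\label{lower}
Let $M$ be closed of volume one, with first positive Laplace eigenvalue $\lambda_1$, and let $V>0$ be constant. For a domain $\Omega$ and $\Omega'=M\setminus\overline\Omega$, the Green function of $-\Delta+V$ satisfies
$$\int_\Omega\int_{\Omega'}G(y,z)^2\,dv(z)\,dv(y)\geq\Big(\frac{4\pi\lambda_1}{V(V+\lambda_1)}\Big)^2|\Omega||\Omega'|.$$
\end{lemma}

\begin{proof}
Put $P=|\Omega||\Omega'|$ and $f=\chi_\Omega-|\Omega|$. Then $\bar f=0$, $\|f\|_2^2=P$, and $\chi_{\Omega'}=|\Omega'|-f$ almost everywhere. Hence
$$\frac1{4\pi}\int_\Omega\int_{\Omega'}G=\frac PV-\langle f,(-\Delta+V)^{-1}f\rangle\geq\frac PV-\frac P{V+\lambda_1}.$$
Now apply the Cauchy--Schwarz inequality.
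\end{proof}

\section{Proof of Theorem \ref{main}}

Until the end of the proof of Proposition \ref{key}, $(M^3,g)$ is complete and noncompact, and $G$ is a positive Green function of the Laplacian, with pole $y$, that tends to zero at infinity. We put $k=k(M)$ and assume that
$$\Lambda:=k+\int_M(R^-)^{3/2}dv<\infty.$$
By the maximum principle, $\{G\geq t\}$ (with $y$ included) is filled for each regular value $t$. The flux of $-\nabla G$ out of any domain containing $y$ is $4\pi$.

\begin{proposition}\label{key}
For every domain $\Omega\ni y$,
$$\Big(\int_{\partial\Omega}G^{5/2}dA\Big)^{1/2}\Big(\int_{\partial\Omega}G^{3/2}dA\Big)^{1/2}\geq\frac c\Lambda.$$
\end{proposition}

We need three lemmas. For a function $u$ write $q=|\nabla u|$ and $\nu=\nabla u/q$. At regular values put
$$w(t)=\int_{\{u=t\}}q^2\,dA,\qquad F(t)=\int_{\{u=t\}}\partial_\nu q\,dA.$$
Quotients by $q$ are taken to be zero where $q=0$. The first lemma is a form of Stern's inequality \cite{St}, as extended by Hirsch, Kazaras and Khuri \cite{HKK}.

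\begin{lemma}\label{stern}
Let $W\subset M$ be a compact smooth region, and let $h\geq0$ be smooth with $h^2\geq2|\nabla h|$. Let $u:W\to[t_1,t_2]$ be a $C^2$ solution of $\Delta u=h|\nabla u|$. Suppose that $t_1,t_2$ are regular values, that $\partial W=u^{-1}\{t_1,t_2\}$, and that every regular level set has at most $k$ components. Then
\begin{align}
w(t_2)-w(t_1)&=\int_{t_1}^{t_2}F\,dt+\int_Whq^2\,dv,\label{w}\\
F(t_2)-F(t_1)&\geq\int_W\Big(\frac{|\nabla^2u|^2}{2q}-\frac12R^-q\Big)dv-4\pi k(t_2-t_1).\label{F}
\end{align}
\end{lemma}

\begin{proof}
Integrating $\Div(q\nabla u)$ gives (\ref{w}).

The function $u$ is smooth where $q>0$. Since $hq$ is Lipschitz, $u\in W^{3,p}$ for all $p<\infty$. The critical values of a $W^{3,p}$ function of three variables form a null set when $p>3$ \cite{DP}. Let $Z$ be the preimage of the critical values.

Where $q>0$, let $K$ be the Gaussian curvature of the level set. The formulas of Bochner and Gauss read
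\begin{align*}
q\Delta q&=|\nabla^2u|^2-|\nabla q|^2+\langle\nabla u,\nabla\Delta u\rangle+Ric(\nabla u,\nabla u),\\
2Ric(\nabla u,\nabla u)&=q^2(R-2K)+(\Delta u)^2-2\Delta u\,\partial_\nu q-|\nabla^2u|^2+2|\nabla q|^2.
\end{align*}
With $\Delta u=hq$ they give
$$\Delta q=\frac{|\nabla^2u|^2}{2q}+\frac q2\big(R-2K+h^2+2\partial_\nu h\big).$$
By the Gauss--Bonnet theorem, at every regular value,
\begin{equation}\label{level}
\int_{\{u=t\}}\frac{\Delta q}q\,dA\geq\int_{\{u=t\}}\Big(\frac{|\nabla^2u|^2}{2q^2}-\frac12R^-\Big)dA-4\pi k.
\end{equation}

Bochner's formula also gives $\Delta\sqrt{q^2+\epsilon}\geq-C_0(q+|\nabla q|)$ on all of $W$, with $C_0$ independent of $\epsilon$. Hence $\Delta q$ is a finite signed measure with the same lower bound. Its total mass is $F(t_2)-F(t_1)$. By the coarea formula $q=0$ almost everywhere on $Z$, and then also $\nabla q=0$ almost everywhere on $Z$. So $\Delta q(Z)\geq0$. Integrating (\ref{level}) over the regular values now gives (\ref{F}).
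\end{proof}

Since the Ricci curvature is unrestricted, we know nothing yet about $\nabla G$ near infinity. We approximate $G$ by solutions with a large coefficient $h$ far out. Such coefficients were used on open manifolds in \cite{HKKZ}.

\begin{lemma}\label{infty}
Let $u=G$ and let $T$ be a regular value. Then $q^3$ and $|\nabla q|^2/q$ are integrable on $\{G<T\}$, and $w(t)\to0$ as $t\to0$.
\end{lemma}

\begin{proof}
Let $B=\{G\geq T\}$, and let $r\geq0$ be a smooth proper function on $M$ with $|\nabla r|\leq1$. For large $L$ choose a filled region $U$ whose interior contains $B$ and $\{r\leq L+1\}$. Choose a smooth function $\zeta$ with $0\leq\zeta'\leq1$, $\zeta(s)=s$ for $s\leq L-1$, and $\zeta(s)=L$ for $s\geq L+1$. Set
$$h=\frac2{L+\delta-\zeta(r)}.$$
Then $h^2\geq2|\nabla h|$. Take $\delta>0$ so small that on $\partial U$ the value $h=2/\delta$ exceeds the absolute value of the mean curvature.

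On $W=U\setminus\operatorname{int}B$ there is a $C^{2,\gamma}$ solution of
$$\Delta u_L=h|\nabla u_L|,\qquad u_L=T\text{ on }\partial B,\qquad u_L=0\text{ on }\partial U,$$
by the Leray--Schauder theorem (see \cite[Section 4]{HKK}). It solves a linear equation with bounded drift. So $0<u_L<T$ in the interior, and $0,T$ are regular values by Hopf's lemma. For regular $t\in(0,T)$, each component of $\{u_L>t\}$ meets $\partial B$ and each component of $\{u_L<t\}$ meets $\partial U$. Thus $B\cup\{u_L\geq t\}$ is filled, and Lemma \ref{stern} applies.

Since $u_L$ is subharmonic, $0\leq u_L\leq G$. As $L\to\infty$ we have $h\to0$ in $C^1_{loc}$. By elliptic estimates and the maximum principle, $u_L\to G$ in $C^2$ on compact subsets of $\{G\leq T\}$. Denote by $q_L,w_L,F_L$ the quantities attached to $u_L$. Then $w_L(T)$ and $F_L(T)$ stay bounded.

On $\partial U$ we have $\partial_\nu q_L=q_L(h-\Div\nu)\geq0$, so $F_L(0)\geq0$. Put $\Theta_L=4\pi kT+\frac12\|R^-\|_{3/2}\|q_L\|_{L^3(W)}$. By (\ref{F}),
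\begin{equation}\label{FL}
F_L(t)\geq\int_{\{u_L<t\}}\frac{|\nabla^2u_L|^2}{2q_L}\,dv-\Theta_L.
\end{equation}
Then (\ref{w}) gives $w_L(t)\leq w_L(T)+T\Theta_L$, and so
$$\|q_L\|_{L^3(W)}^3=\int_0^Tw_L\,dt\leq Tw_L(T)+T^2\Theta_L.$$
The right side grows only linearly in $\|q_L\|_{L^3(W)}$. Hence this norm and $\Theta_L$ stay bounded. By (\ref{FL}) at $t=T$, so does $\int_W|\nabla^2u_L|^2/q_L$. Fatou's lemma proves both integrability claims.

Return to $u=G$. By the Cauchy--Schwarz inequality, $q|\nabla q|$ is integrable on $\{G<T\}$. Also $\int_{\{G<t\}}q^2dv=4\pi t$. By completeness there are compactly supported cutoffs $0\leq\eta\leq1$ that equal $1$ on $\{G\geq t\}$ and have arbitrarily small gradient. Integrating $\Div(\eta q\nabla G)$ over $\{G<t\}$ and passing to the limit, we get
$$w(t)\leq\int_{\{G<t\}}q|\nabla q|\,dv.$$
This tends to zero with $t$.
\end{proof}

The next estimate is an integral version of the average gradient estimates of Munteanu and Wang \cite{MW} and of Colding and Minicozzi \cite{CM}, who assume pointwise curvature bounds.

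\begin{lemma}\label{energy}
For $q=|\nabla G|$ and every $\tau>0$,
$$\int_{\{G\leq\tau\}}q^3\,dv\leq C\Lambda\tau^3,\qquad\int_{\{G\leq\tau\}}q|\nabla q|\,dv\leq C\Lambda\tau^2.$$
\end{lemma}

\begin{proof}
Set
$$I=\int_M\frac{|\nabla q|^2}{q\,(G+\tau)^2}\,dv,\qquad J=\int_M\frac{q^3}{(G+\tau)^4}\,dv=\int_0^\infty\frac{w(t)}{(t+\tau)^4}\,dt.$$
Near the pole, $q$ is comparable to $G^2$ and $|\nabla q|=O(G^3)$. So $w=O(t^2)$ and $F=O(t)$ as $t\to\infty$. Together with Lemma \ref{infty}, this shows that $I$ and $J$ are finite.

By (\ref{w}), $w$ extends to a locally absolutely continuous function with $w'=F$. Since $w(0^+)=0$, integration by parts gives
\begin{equation}\label{hardy}
3J=\int_0^\infty\frac{F(t)}{(t+\tau)^3}\,dt\leq\int_M\frac{q|\nabla q|}{(G+\tau)^3}\,dv\leq\sqrt{IJ}.
\end{equation}
Hence $J\leq I/9$.

Harmonic functions in dimension three satisfy $|\nabla^2G|^2\geq\frac32|\nabla q|^2$. So (\ref{F}) shows that $F$ agrees almost everywhere with a function of locally bounded variation, and that as measures
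$$dF\geq\Big(\int_{\{G=t\}}\Big(\frac{3|\nabla q|^2}{4q^2}-\frac12R^-\Big)dA-4\pi k\Big)dt.$$
Multiply by $(t+\tau)^{-2}$ and integrate by parts between regular values $t_1<t_2$. The boundary term at $t_2$ vanishes as $t_2\to\infty$. Since $w(0^+)=0$ and $w>0$ at regular values, we can let $t_1\to0$ through values with $F(t_1)\geq0$. Using the equality in (\ref{hardy}) and then H\"older's inequality, we obtain
$$\frac34I\leq6J+\frac12\int_M\frac{R^-q}{(G+\tau)^2}\,dv+\frac{4\pi k}\tau
\leq\frac23I+\frac12\|R^-\|_{3/2}\Big(\frac J{\tau^2}\Big)^{1/3}+\frac{4\pi k}\tau.$$
Therefore $\tau I\leq6\|R^-\|_{3/2}(\tau I)^{1/3}+48\pi k$, and so $9J\leq I\leq C\Lambda/\tau$. On $\{G\leq\tau\}$ this gives $\int q^3\leq C\Lambda\tau^3$ and $\int|\nabla q|^2/q\leq C\Lambda\tau$. The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
For $a,\tau>0$ define
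$$m(t)=a\big(\tau^{-1/2}t^{5/2}+\tau^{1/2}t^{3/2}\big),\qquad X=\frac{m(G)}{\max\{q,m(G)\}}\,\nabla G.$$
The field $X$ is locally Lipschitz on $M\setminus\{y\}$, and $|X|\leq m(G)$. Near $y$ we have $q=O(G^2)$, so $X=\nabla G$ there. The divergence theorem gives
\begin{equation}\label{flux}
4\pi\leq\int_{\partial\Omega}m(G)\,dA+\int_{M\setminus\{y\}}|\Div X|\,dv.
\end{equation}

Almost everywhere on $\{q\leq m(G)\}$ we have $\Div X=0$. On $\{q>m(G)\}$, the bound $0<tm'\leq\frac52m$ gives
$$|\Div X|\leq m'(G)\,q+\frac{m(G)|\nabla q|}q\leq\frac1{m(G)}\Big(\frac{5q^3}{2G}+q|\nabla q|\Big).$$
Let $t=2^i\tau$ with $i\in\mathbb Z$. On $\{t<G\leq2t\}$ we have $m(G)\geq a\,2^{|i|/2}t^2$. By Lemma \ref{energy}, this set contributes at most $C\Lambda2^{-|i|/2}/a$ to the last integral in (\ref{flux}). Sum over $i$, and take $a=C_1\Lambda$ with $C_1$ a large absolute constant. Then that integral is at most $2\pi$, so
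$$2\pi\leq C_1\Lambda\Big(\tau^{-1/2}\int_{\partial\Omega}G^{5/2}dA+\tau^{1/2}\int_{\partial\Omega}G^{3/2}dA\Big).$$
Minimizing over $\tau$ proves the proposition.
\end{proof}

It remains to average over the pole.

\begin{proof}[Proof of Theorem \ref{main}]
(i) Take $G$ from Lemma \ref{green}, with $\sigma=S$. By Lemma \ref{top}, $\Lambda\leq1+b+\beta$. The symmetry of $G$ and (\ref{Gs}) give
$$\int_\Omega\int_{\partial\Omega}G_y^s\,dA\,dv(y)\leq CS^{-s}|\partial\Omega|\,|\Omega|^{1-s/3},\qquad s=\tfrac32,\ \tfrac52.$$
Integrate Proposition \ref{key} over $y\in\Omega$ and use the Cauchy--Schwarz inequality. The result is $c|\Omega|/\Lambda\leq CS^{-2}|\partial\Omega||\Omega|^{1/3}$, which is (i).

(ii) The statement is scale invariant, so assume $|M|=1$. Then $\lambda_1\geq S$. Since $\|f\|_6\leq\|f-\bar f\|_6+\|f\|_2$, Lemma \ref{green} applies with $V=S$ and $\sigma=S/2$. Test functions concentrating at a point show that $S$ is at most the Euclidean Sobolev constant. So the metric $\hat g$ of Lemma \ref{blow} satisfies
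$$\int(\hat R^-)^{3/2}d\hat v=\int_M\big((R-8S)^-\big)^{3/2}dv\leq C(1+\beta).$$
Let $y\in\Omega$ and $z\in\Omega'=M\setminus\overline\Omega$. Proposition \ref{key} for $\hat g$, together with Lemma \ref{top} and (\ref{hat}), gives
$$\frac{c\,G(y,z)^2}{1+b+\beta}\leq\Big(\int_{\partial\Omega}G_y^{5/2}G_z^{3/2}dA\Big)^{1/2}\Big(\int_{\partial\Omega}G_y^{3/2}G_z^{5/2}dA\Big)^{1/2}.$$
Integrate over $\Omega\times\Omega'$, and put $P=|\Omega||\Omega'|$. By Lemma \ref{lower}, the left side gives at least $cS^{-2}P/(1+b+\beta)$. By the Cauchy--Schwarz inequality and (\ref{Gs}), the right side gives at most $CS^{-4}|\partial\Omega|P^{1/3}$. Since $P\geq\frac12\min\{|\Omega|,|\Omega'|\}$, (ii) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
By H\"older's inequality, $Y\|f\|_6^2\leq8\|\nabla f\|_2^2+\alpha\|f\|_6^2$. Apply Theorem \ref{main}(i) with $S=(Y-\alpha)/8$.
\end{proof}

\section{Nonnegative scalar curvature and the sharp inequality}

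On $\mathbb R^3$ the metric $G_y^2g$ is the unit cylinder, and Theorem \ref{sharp} says that its cross-sections have area at least $4\pi$. In general, $R\geq0$ makes $G_y^2g$ satisfy the energy condition of the Einstein--Maxwell equations, with electric field the gradient of $\log G_y$. The argument below is the one behind Gibbons' area--charge inequality \cite{Gi}. To deal with the ends we use Gromov's $\mu$-bubbles. They were combined with a different cylindrical metric in \cite{CL2}.

We use the following result; see \cite[Section 3]{CL1}. Let $W^3$ be compact with $\partial W=\partial_+\sqcup\partial_-$. Let $h$ be smooth in the interior, with $h\to\pm\infty$ at $\partial_\pm$. Let $E_0$ be a smooth region that contains a neighborhood of $\partial_+$ and avoids a neighborhood of $\partial_-$. Then
$$\mathcal A(E)=|\partial E\cap\operatorname{int}W|-\int_W(\chi_E-\chi_{E_0})\,h\,dv$$
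has a smooth minimizer among the sets that agree with $E_0$ near $\partial W$. The second variation with constant speed shows that each interior boundary component $\Sigma$ of the minimizer satisfies
\begin{equation}\label{bubble}
\int_\Sigma\big(R+h^2-2|\nabla h|\big)dA\leq4\pi\chi(\Sigma)\leq8\pi.
\end{equation}

\begin{proposition}\label{charge}
Let $(M^3,g)$ be complete and noncompact, with $R\geq0$ and $k=k(M)<\infty$. Let $G$ be a positive Green function of the Laplacian with pole $y$. Then $\int_{\partial\Omega}G^2dA\geq4\pi/k$ for every domain $\Omega\ni y$.
\end{proposition}

\begin{proof}
Let $u=G+\epsilon$ with $\epsilon>0$, and let $\varphi=\log u$. The metric $\tilde g=u^2g$ is complete on $M\setminus\{y\}$. Since $\Delta\varphi=-|\nabla\varphi|^2$,
\begin{equation}\label{EM}
\tilde R=u^{-2}\big(R-4\Delta\varphi-2|\nabla\varphi|^2\big)\geq2|d\varphi|_{\tilde g}^2.
\end{equation}
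Let $a=\int_{\partial\Omega}u^2dA$ be the $\tilde g$-area of $\partial\Omega$.

Choose a smooth proper function $\rho$ on $M\setminus\{y\}$ with $|d\rho|_{\tilde g}\leq1$, such that $\rho\leq0$ in $\Omega$ and $\rho\geq0$ outside $\Omega$. Let $\pm L$ be regular values. On $W=\{|\rho|\leq L\}$ put $h=-\frac\pi L\tan\frac{\pi\rho}{2L}$. Then $h^2-2|dh|_{\tilde g}\geq-\pi^2/L^2$.

Let $E$ minimize $\mathcal A$ in $(W,\tilde g)$, with $E_0=\Omega\cap W$. By the sign of $h$, the volume term of $\mathcal A(E)$ equals $\int_{E\triangle E_0}|h|\,d\tilde v\geq0$. So the interior boundary of $E$ has $\tilde g$-area at most $\mathcal A(E_0)=a$.

Take the component containing $y$ of the closure of $E\cup\{\rho<-L\}$ in $M$, and fill it. The boundary $\Gamma$ of the filled region consists of at most $k$ interior boundary components of $E$. By (\ref{bubble}) and (\ref{EM}),
$$\int_\Gamma|d\varphi|_{\tilde g}^2\,d\tilde A\leq4\pi k+\frac{\pi^2a}{2L^2}.$$
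The flux of $-\nabla u$ through $\Gamma$ is $4\pi$, and $|\nabla u|\,dA=|d\varphi|_{\tilde g}\,d\tilde A$. Hence
$$16\pi^2\leq\Big(\int_\Gamma|d\varphi|_{\tilde g}\,d\tilde A\Big)^2\leq a\Big(4\pi k+\frac{\pi^2a}{2L^2}\Big).$$
Let $L\to\infty$, and then $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
The surface inequality in (i) follows from Proposition \ref{charge} and Lemma \ref{top}. For the one in (ii), apply them to the scalar-flat metric $\hat g$ of Lemma \ref{blow} with $V=R/8$, and use (\ref{hat}) with $s=2$.

For the pointwise inequalities we may change the sign of $f$, so that $f(y)\geq0$ in (i) and $f(y)\geq f(z)$ in (ii). Apply the surface inequality to $\{f>t\}$, for the regular values $t$ in $(0,f(y))$ or in $(f(z),f(y))$ respectively. Then integrate in $t$ using the coarea formula.
\end{proof}

\begin{remark}
Suppose $M=\mathbb R^3$, $R\geq0$, and $g=(1+m/2r)^4|dx|^2$ near infinity. For the minimal Green function, the integral of $G_y^2$ over a large coordinate sphere is $4\pi(1+m/r+O(r^{-2}))$. So Theorem \ref{sharp} contains the positivity of the mass $m$. A proof of the positive mass theorem using the level sets of $G_y$ was given in \cite{AMO}. What matters for us is that the surface $\partial\Omega$ is arbitrary.
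\end{remark}

\begin{proof}[Proof of Corollary \ref{yam}]
Here $R\equiv Y$, so Lemma \ref{green} applies with $\sigma=V=Y/8$. The second variation of the Yamabe quotient at $f=1$ gives $8\lambda_1+Y\geq5Y$, that is, $\lambda_1\geq4V$. Multiply the surface inequality in Theorem \ref{sharp}(ii) by $G(y,z)^2$, and integrate over $\Omega\times\Omega'$. With $P=|\Omega||\Omega'|$, Lemma \ref{lower} and (\ref{Gs}) give
$$\frac{4\pi}{1+b}\cdot\frac{16}{25}\Big(\frac{4\pi}V\Big)^2P\leq9\Big(\frac{4\pi}V\Big)^4P^{1/3}|\partial\Omega|.$$
This is the asserted inequality.
\end{proof}

\section{Examples and proof of Theorem \ref{high}}

\begin{example}
Let $U=(1+|x|^2)^{-1/2}$ on $\mathbb R^3$, and let $g_\delta=(U+\delta)^4|dx|^2$ with $0<\delta<1$. This metric is complete, and $R=24U^5(U+\delta)^{-5}>0$. So $b=\beta=0$. Its Yamabe constant is that of the round sphere, $Y=24(\int U^6dx)^{2/3}$. Since $U\leq1$,
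$$\alpha=24\Big(\int U^{15/2}(U+\delta)^{-3/2}dx\Big)^{2/3}\leq\frac Y{1+\delta},$$
and $\alpha\to Y$ as $\delta\to0$. The domain $\{|x|<1/\delta\}$ has volume at least $c$, and boundary area at most $64\pi\delta^2\leq C(Y-\alpha)^2$. Thus no uniform inequality holds up to $\alpha=Y$, and the exponent $2$ in (\ref{iso}) cannot be lowered.
\end{example}

\begin{example}
Let $z_1,\dots,z_k$ be equally spaced on a great circle of the round $S^3$, and let $y$ lie on the orthogonal great circle. Multiply the round metric by the fourth power of the sum of the conformal Green functions with poles $z_i$. The result is scalar-flat, has $k$ asymptotically flat ends, and has $b=k-1$. By symmetry its minimal Green function $G_y$ is asymptotic to $1/(kr)$ on each end. The integral of $G_y^2$ over $k$ large spheres, one in each end, tends to $4\pi/k$. So the surface inequality in Theorem \ref{sharp}(i) is sharp for every $b$.
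\end{example}

The last construction joins two flat tori along a set of small area but definite capacity. The scaling is that of the ``crushed ice'' problem \cite{RT}. We include $n=3$, and constants may now depend on $n$.

\begin{proof}[Proof of Theorem \ref{high}]
Put $m=3$ if $n=3$, and $m=n-1$ if $n\geq4$. For a large integer $j$ let $s=1/j$, and define $\epsilon\ll s$ by $\epsilon^{m-2}=s^m$. Let $r$ be the distance to $s\mathbb Z^m$ in $\mathbb R^m$. Fix a smooth function $0\leq\theta\leq1$ that equals $1$ on $[0,\frac14]$ and $0$ on $[\frac13,\infty)$. Give $N=\{r\geq\epsilon\}$ the metric
$$\phi^{4/(m-2)}|dx|^2,\qquad\phi=1+\theta(r/s)\,(\epsilon/r)^{m-2}.$$
Then $1\leq\phi\leq2$ and $|\Delta\phi|\leq C\epsilon^{m-2}s^{-m}=C$. So the metric is uniformly equivalent to the flat one and has bounded scalar curvature. Near each boundary sphere it is a Schwarzschild metric outside its horizon, so it doubles smoothly.

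If $n=3$, let $D=N/\mathbb Z^3$. If $n\geq4$, let $D=(\mathbb R\times N)/\Gamma$ with the product metric. Here $e_0$ is the unit vector of the factor $\mathbb R$, and $\Gamma$ is the lattice generated by
$$e_0-se_1,\quad e_1-se_2,\quad\dots,\quad e_{m-1}-se_m,\quad e_m.$$
This lattice has covolume one and tends to $\mathbb Z^n$ as $j\to\infty$. Its projection to $\mathbb R^m$ is exactly $s\mathbb Z^m$. So $D$ is a torus minus a tube around a single closed geodesic, and is diffeomorphic to $S^1\times(T^{n-1}\setminus\text{ball})$.

Let $M_j$ be the double of $D$. Its scalar curvature is bounded, and its volume is bounded above and below. It is cut into equal halves by $\partial D$, and
$$|\partial D|\leq C\epsilon^{m-1}s^{-m}=C\epsilon\to0.$$

It remains to prove the Sobolev inequality, for which we may use the flat metric. We extend a function $f$ on $D$ into each deleted $m$-dimensional ball by
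$$f_*+\eta(r/\epsilon)\,(f\circ\iota-f_*).$$
Here $f_*$ is the average of $f$ over the surrounding annulus $\{\epsilon<r<2\epsilon\}$, $\iota$ is the inversion in $\{r=\epsilon\}$, and $\eta$ is a fixed cutoff with $\eta(1)=1$ that vanishes on $[0,\frac12]$. For $n\geq4$ this is done in each slice $\{x_0\}\times\mathbb R^m$. The extension is uniformly bounded in $L^2$ and commutes with $\partial/\partial x_0$. The other derivatives are controlled by the Poincar\'e inequality on the annulus. So the Dirichlet integral grows by at most a factor $C$.

Now let $f_\pm$ be the restrictions of $f\in C^\infty(M_j)$ to the two copies of $D$. The Sobolev inequality on the torus gives constants $c_\pm$ with
$$\|f_\pm-c_\pm\|_{L^{2n/(n-2)}(D)}\leq C\|\nabla f\|_2.$$
The function $\psi=f_+-f_-$ vanishes on $\partial D$. Consider the cubes of side $s$ centered at the points of $s\mathbb Z^m$. Along each ray from the center to the boundary of such a cube, $\psi^2\leq\epsilon^{2-m}\int_{r\geq\epsilon}(\partial_r\psi)^2r^{m-1}dr$. Hence
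$$\int_D\psi^2\leq Cs^m\epsilon^{2-m}\int_D|\nabla\psi|^2=C\int_D|\nabla\psi|^2.$$
It follows that $|c_+-c_-|\leq C\|\nabla f\|_2$, and so $\|f-\bar f\|_{2n/(n-2)}\leq C\|\nabla f\|_2$. Rescaling to volume one proves the theorem.
\end{proof}

\begin{remark}
For $n=3$ these manifolds have $\beta\leq C$, $S\geq c$, $b=j^3+5$ and $|\partial D|\leq Cj^{-3}$. So the order $1/b$ in Theorem \ref{main}(ii) is attained. In dimension three, a cut of small area and large capacity must be paid for by topology or by negative scalar curvature. From dimension four on, one long thin tube is enough.
\end{remark}

\end{document}
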